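\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bB}{\mathbb B}
\newcommand{\ii}{{\rm i}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cN}{{\cal N}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\title{A sharp recurrence criterion for a tracer\\ in a planar incompressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Brownian motion in a steady, isotropic, divergence free Gaussian drift in the plane, for spectra that give logarithmic superdiffusion. At any strength of the disorder, we find a necessary and sufficient condition for recurrence. If the spectral density behaves like $\log^a(1/|k|)$ at the origin, the tracer is recurrent exactly when $a\le1$. In the recurrent case we determine the order of its occupation times and prove an exponential limit law. We also show that the planar self-repelling Brownian polymer, started from its stationary profile, is recurrent.
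\end{abstract}

\section{Introduction}

A particle that is carried by a steady planar flow and undergoes molecular diffusion obeys the equation
\begin{equation}\label{sde}
dX(t)=V(X(t))\,dt+\sqrt2\,dB(t),\qquad X(0)=0.
\end{equation}
Here $B$ is a standard Brownian motion in $\R^2$. The field $V$ is independent of $B$, centered, Gaussian, stationary, isotropic and divergence free. Its law is then determined by a scalar spectral density $s(|k|)$.

If the stream function of $V$ has finite variance, the particle is diffusive. The borderline case, $0<s(0+)<\infty$, is that of the curl of a mollified Gaussian free field. T\'oth and Valk\'o \cite{TV} proved that the motion is then superdiffusive, and conjectured that the mean square displacement is of order $t\sqrt{\log t}$. Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT} showed this for the Laplace transform, up to powers of $\log\log t$. Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} obtained the exact order, and Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved a quenched invariance principle. For time dependent fields see \cite{FW}, and for power law spectra see \cite{KO,ABK2}.

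These results describe how far the particle goes. We ask whether it comes back. Planar Brownian motion is only marginally recurrent, so even a logarithmic gain in diffusivity may change its type. Adding the modes of $V$ one scale at a time suggests that the effective diffusivity at wave number $\xi$ is
\begin{equation}\label{D}
D(\xi):=\left(1+2\pi\int_{\xi\wedge1}^1\frac{s(r)}{r}\,dr\right)^{1/2}.
\end{equation}
By analogy with the Chung--Fuchs test \cite{CF}, one would then expect recurrence exactly when
\begin{equation}\label{test}
\int_0^1\frac{d\xi}{\xi D(\xi)}=\infty .
\end{equation}

The classical criteria do not give this. The test of \cite{CF} needs independent increments. The theorems of Conze \cite{Conze} and Schmidt \cite{Schmidt} allow stationary increments, but concern the diffusive scale. The process is not reversible, so the usual electrical arguments do not apply. Gaudilli\`ere and Landim \cite{GL} gave a Dirichlet principle for non-reversible chains, and used it to prove recurrence of planar cycle walks under a second moment condition. In our setting, an argument of this kind with deterministic test functions produces $D^2$ in place of $D$, and gives no information on transience. To our knowledge no sharp criterion was known.

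We prove that \eqref{test} is the correct criterion for spectra of logarithmic type, see Theorem \ref{thm:main}. The disorder need not be small. In the recurrent case we obtain the analogue of the Kallianpur--Robbins law \cite{KR}, see Theorem \ref{thm:occ}. For the curl of the free field, the time spent in a disc up to time $t$ is of order $\sqrt{\log t}$. Finally we consider the other model of \cite{TV}, the self-repelling Brownian polymer, which is the continuous counterpart of the ``true'' self-avoiding walk of \cite{APP}. We show in Theorem \ref{thm:pol} that it is recurrent.

The main step is a two-sided bound on the averaged resolvent at each wave number, with no loss beyond a constant factor. As in \cite{LQSY,KO,TV,CHT}, we write the generator of the environment process in terms of creation and annihilation operators. Our test functions are built from modes whose wave numbers increase geometrically, in the spirit of the scale by scale correctors of \cite{CMOW}. The additional ingredient is a family of weighted norms in which creating such a mode is a strict contraction, and in which all other terms gain a power of $D$, uniformly in the order of the chaos. This lets us measure errors with almost the effective diffusivity, instead of the molecular one.

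Section \ref{sec2} contains the assumptions and results. Section \ref{sec3} collects what we need about Wiener chaos. Theorems \ref{thm:main} and \ref{thm:occ} are proved in Section \ref{sec4}, and the polymer is treated in Section \ref{sec5}.

\section{Preliminaries and statement of the results}\label{sec2}

\subsection{Notation}

We write $f\preceq g$ if $f\le Cg$, and $f\approx g$ if also $g\preceq f$. The constants may depend on the law of the field, but never on $t$ or on the parameters $\lambda,q,\beta,\delta$ below. The disc of radius $r$ centered at $0$ is $\bB_r$. Scalar products are linear in the first argument, and $a\cdot b=a_1b_1+a_2b_2$ also for complex vectors.

The field is defined on its canonical space $(\Omega,\bP)$, with expectation $\E$ and shifts $\tau_x$, so that $V(x,\omega)=V(0,\tau_x\omega)$. For a fixed $\omega$, the law of the path and its expectation are $P^\omega$ and $E^\omega$. We put ${\bf E}:=\E E^\omega$.

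\subsection{The velocity field}

Let $\sigma(k):=(-k_2,k_1)/|k|$. The covariance of $V$ is
\begin{equation}\label{cov}
\E[V(x)\otimes V(0)]=\int_{\R^2}e^{\ii k\cdot x}\,\sigma(k)\otimes\sigma(k)\,s(|k|)\,dk ,
\end{equation}
where $s\ge0$ is locally integrable on $(0,\infty)$. We assume that $\int_1^\infty r^Ns(r)dr<\infty$ for every $N$, and that for some $\eta\in(0,1]$
\begin{equation}\label{hyp}
s(\xi)\preceq D(\xi)^{2-\eta},\qquad 0<\xi\le1 .
\end{equation}
This holds for every bounded $s$. It also holds if $s(\xi)\approx\log^a(e/\xi)$ on $(0,1]$, for any $a\in\R$.

We record some consequences. The function $D\ge1$ is non-increasing, and on $(0,1]$
\begin{equation}\label{nu}
\nu(dr):=-dD(r)=\frac{\pi s(r)}{rD(r)}\,dr\preceq D(r)^{1-\eta}\,\frac{dr}{r}.
\end{equation}
Thus $D^\eta$ is a Lipschitz function of $\log\xi$, and so
\begin{equation}\label{slow}
1\le \frac{D(r)}{D(\xi)}\le\big(1+C\log(\xi/r)\big)^{1/\eta},\qquad 0<r\le\xi .
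\end{equation}
Together with \eqref{hyp} this gives
\begin{equation}\label{ints}
\int_0^{\xi\wedge1}s(r)\,dr\preceq \xi D(\xi)^{2-\eta},\qquad \xi>0 .
\end{equation}
In particular \eqref{cov} converges. Almost surely $V$ is smooth and grows sublinearly, so \eqref{sde} has a unique global solution.

\subsection{Main results}

We call a path \emph{recurrent} if it spends an infinite time in every open disc, and \emph{transient} if $|X(t)|\to\infty$.

\begin{thm}\label{thm:main}
Let $V$ be as above. If \eqref{test} holds, then for $\bP$-a.e.\ $\omega$ the solution of \eqref{sde} is $P^\omega$-a.s.\ recurrent. If \eqref{test} fails, then for $\bP$-a.e.\ $\omega$ it is $P^\omega$-a.s.\ transient.
\end{thm}

For $t\ge1$ define
\[
\Gamma(t):=1+\int_{t^{-1/2}}^1\frac{d\xi}{\xi D(\xi)},\qquad
\gamma_\omega(t):=\frac1\pi\int_0^\infty e^{-r/t}P^\omega\big(X(r)\in\bB_1\big)\,dr .
\]

\begin{thm}\label{thm:occ}
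Suppose that \eqref{test} holds. Then, for $\bP$-a.e.\ $\omega$ and every bounded Borel function $\phi$ with compact support,
\begin{equation}\label{KRlaw}
\frac1{\gamma_\omega(t)}\int_0^t\phi(X(r))\,dr\ \Longrightarrow\ {\bf e}\int_{\R^2}\phi(x)\,dx,\qquad t\to\infty,
\end{equation}
in law under $P^\omega$, where ${\bf e}$ is exponential with mean one. Moreover, for $t\ge1$ and $\delta>0$,
\begin{equation}\label{order}
\E\gamma_\omega(t)\approx\Gamma(t),\qquad
\bP\big(\gamma_\omega(t)\le\delta\Gamma(t)\big)\preceq\delta+\frac1{\Gamma(t)} .
\end{equation}
\end{thm}

\begin{remark}
Let $s(\xi)\approx\log^a(e/\xi)$ on $(0,1]$, with $a>-1$. Then $D(\xi)\approx\log^{(1+a)/2}(e/\xi)$. For $a<1$ the tracer is recurrent, with occupation times of order $(\log t)^{(1-a)/2}$. For $a=1$ it is recurrent, with occupation times of order $\log\log t$. For $a>1$ it is transient.
\end{remark}

We now describe the polymer. Let $U(x)=\int e^{\ii k\cdot x}s_0(|k|)dk$ be a Schwartz function with $s_0\ge0$. Let $V_0$ be the centered stationary Gaussian field with covariance
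\begin{equation}\label{covp}
\E[V_0(x)\otimes V_0(0)]=\int_{\R^2}e^{\ii k\cdot x}\,\frac{k\otimes k}{|k|^2}\,s_0(|k|)\,dk .
\end{equation}
The polymer starts at $0$ and solves
\begin{equation}\label{pol}
dX(t)=V_t(X(t))\,dt+\sqrt2\,dB(t),\qquad
V_t(x):=V_0(x)-\int_0^t\nabla U(x-X(r))\,dr .
\end{equation}
With this choice of $V_0$, the field seen from the tip of the polymer is stationary in time, see \cite{HTV,TV}.

\begin{thm}\label{thm:pol}
The solution of \eqref{pol} is almost surely recurrent.
\end{thm}

\begin{remark}
We do not prove that $\gamma_\omega(t)/\Gamma(t)$ converges. Condition \eqref{hyp} excludes power law singularities of $s$. Theorem \ref{thm:pol} concerns almost every initial profile, and does not cover $V_0=0$.
\end{remark}

\section{An interlude on Wiener chaos}\label{sec3}

We begin with a general fact that takes care of all questions about domains.

\begin{lemma}\label{lem:en}
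Let $L$ generate a strongly continuous contraction semigroup on a Hilbert space, and let $S\ge0$ be self-adjoint. Suppose that $S$ has a core $\cC\subset\Dom L\cap\Dom L^*$ on which $L+L^*=-2S$. Then every $u\in\Dom L$ belongs to $\Dom S^{1/2}$, and $\|S^{1/2}u\|^2\le-\re\langle Lu,u\rangle$.
\end{lemma}

\begin{proof}
The Hermitian form $b(u,v):=-\frac12(\langle Lu,v\rangle+\langle u,Lv\rangle)$ is non-negative on $\Dom L$. For $v\in\cC$ it equals $\langle u,Sv\rangle$. Hence
\[
|\langle u,Sv\rangle|^2\le b(u,u)\langle v,Sv\rangle
\]
for $v\in\cC$, and so for all $v\in\Dom S$. Take $v=\one_{[0,n]}(S)u$ and let $n\to\infty$.
\end{proof}

The map $V_j(x)\mapsto e^{\ii k\cdot x}\sigma_j(k)$ identifies the complex first chaos with $L^2(s(|k|)dk)$. By the Wiener--It\^o decomposition, $L^2(\bP)$ is the symmetric Fock space over this space. We regard its elements as functions of a finite set $K\subset\R^2$, square integrable for the measure $\mu$ given by
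\[
\int F\,d\mu:=F(\emptyset)+\sum_{n\ge1}\frac1{n!}\int F(\{k_1,\dots,k_n\})\prod_{j=1}^ns(|k_j|)\,dk_j ,
\]
see \cite{Janson,Meyer}. Then $\E F=F(\emptyset)$, and the constant $1$ is $\one_\emptyset$. We write $K\cup k$ and $K\setminus k$ for adding and removing a point. By the definition of $\mu$,
\begin{equation}\label{mecke}
\int\sum_{k\in K}F(K\setminus k,k)\,\mu(dK)=\iint F(K,k)\,s(|k|)\,dk\,\mu(dK),\qquad F\ge0 .
\end{equation}
A function has \emph{finite order} if it vanishes on all sets of sufficiently large cardinality.

For $q\in\R^2$ consider the semigroup
\[
P^q_tF(\omega):=E^\omega\big[e^{\ii q\cdot X(t)}F(\tau_{X(t)}\omega)\big].
\]
By incompressibility, the transition densities for the drifts $V$ and $-V$ are transposes of one another. Hence $\tau_{X(t)}\omega$ is stationary, $P_t^q$ is a contraction on $L^2(\bP)$, and its adjoint is the corresponding operator for the drift $-V$. Put
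\[
p(K):=q+\sum_{k\in K}k,\qquad \kappa(K):=|q|+\sum_{k\in K}|k|,\qquad D_K:=D(\kappa(K)).
\]
In integrals with respect to $\mu$ we abbreviate these to $p,\kappa,D$.

Let $\cC$ consist of those $F\in L^2(\mu)$ of finite order on whose support $\kappa$ is bounded. It is a core for multiplication by $|p|^2$. For $F\in\cC$ the field $F(\tau_x\omega)$ is smooth in $x$, and its derivatives have all moments. By It\^o's formula $P^q_t$ is strongly continuous, and its generator $L_q$ acts on $\cC$ as $(\nabla+\ii q)^2+V(0)\cdot(\nabla+\ii q)$. The same holds for the adjoint, with $-V$ in place of $V$.

The operator $\nabla+\ii q$ is multiplication by $\ii p$. Multiplication by $V_j(0)$ is the sum of the creation and annihilation operators of $\sigma_j$. Since $\sigma(k)\cdot k=0$, we have
\begin{equation}\label{inc}
\sigma(k)\cdot p(K\cup k)=\sigma(k)\cdot p(K).
\end{equation}
Therefore $L_q=-|p|^2+A$ and $L_q^*=-|p|^2-A$ on $\cC$, where
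\begin{equation}\label{A}
AF(K)=\ii\,p(K)\cdot\left(\sum_{k\in K}\sigma(k)F(K\setminus k)+\int\sigma(k)F(K\cup k)\,s(|k|)\,dk\right).
\end{equation}
If $\lambda>0$, $u\in\Dom L_q$ and $f=(\lambda-L_q)u$, it follows that
\begin{equation}\label{weak}
\langle f,h\rangle=\big\langle u,(\lambda+|p|^2+A)h\big\rangle,\qquad h\in\cC ,
\end{equation}
and, by Lemma \ref{lem:en},
\begin{equation}\label{energy}
\int(\lambda+|p|^2)|u|^2\,d\mu\le\re\langle f,u\rangle .
\end{equation}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:occ}}\label{sec4}

\subsection{Outline of the argument}

\subsubsection{The resolvent estimate}

Let $\Lambda\ge4$ be a constant, depending only on $s$, which is fixed in Section \ref{sec:key}. We call $K$ \emph{peaked} if it is empty, or if
\begin{equation}\label{peak}
K=K^\circ\cup k,\qquad \Lambda\kappa(K^\circ)<|k|\le1 .
\end{equation}
This notion depends on $q$. The decomposition \eqref{peak} is unique, because $k$ is the largest element of $K$. Moreover
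\begin{equation}\label{peak2}
|k|-\kappa(K^\circ)\le|p(K)|\le\kappa(K)=|k|+\kappa(K^\circ).
\end{equation}
In particular $|p|\approx\kappa\ge|q|$ on peaked sets.

\begin{proposition}\label{prop:key}
Let $0<\lambda\le|q|^2$, $u\in\Dom L_q$ and $f=(\lambda-L_q)u$. Put
\begin{equation}\label{cE}
\cE^2:=\int(\lambda+|p|^2)|u|^2\,d\mu+\int_{\{K\ne\emptyset\ {\rm peaked}\}}\frac{|f|^2}{|p|^2}\,d\mu .
\end{equation}
Then
\begin{equation}\label{key}
|\E f|^2\preceq|q|^2D(|q|)\,\cE^2,\qquad |\E u|^2\preceq\frac{\cE^2}{|q|^2D(|q|)} .
\end{equation}
\end{proposition}

The proof occupies Sections \ref{sec:key}--\ref{sec:flat}.

\subsubsection{The averaged Green function}

\begin{corollary}\label{cor:G}
For $0<\lambda\le|q|^2$,
\[
G_\lambda(q):=\int_0^\infty e^{-\lambda t}\,{\bf E}\,e^{\ii q\cdot X(t)}\,dt\approx\frac1{|q|^2D(|q|)} .
\]
\end{corollary}

\begin{proof}
Take $f=1$. Then $\E u=G_\lambda(q)$, which is real because $X$ and $-X$ have the same averaged law. By \eqref{energy}, $\cE^2\le G_\lambda(q)$. The two inequalities in \eqref{key} give the lower and the upper bound, respectively.
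\end{proof}

For $|q|^2<\lambda$ we use $|G_\lambda(q)|\le1/\lambda$. Thus, for $\lambda\le1$,
\begin{equation}\label{upper}
{\bf E}\int_0^\infty e^{-\lambda t}e^{-|X(t)|^2/2}\,dt=\frac1{2\pi}\int e^{-|q|^2/2}G_\lambda(q)\,dq\preceq\Gamma(1/\lambda).
\end{equation}

\subsubsection{A bound on the probability of escape}

A lower bound in \eqref{upper} would not imply recurrence, because the mean could come from rare environments. The next result excludes this. Let $\ell(t)$ be the time spent in $\bB_1$ up to time $t$, and let $\zeta_\lambda$ be an independent exponential time of rate $\lambda$.

\begin{proposition}\label{prop:cap}
For $\lambda,\beta\in(0,1]$,
\[
{\bf E}\,e^{-\beta\ell(\zeta_\lambda)}\preceq\frac1{\beta\,\Gamma(1/\lambda)} .
\]
\end{proposition}

This is proved in Section \ref{sec:cap}.

\subsubsection{Proof of Theorem \ref{thm:main} and of \eqref{order}}

For a fixed $\omega$, the process $X$ is a non-explosive elliptic diffusion with smooth coefficients. Such a diffusion is either a.s.\ recurrent or a.s.\ transient, and its type does not depend on the starting point, see \cite{Pinsky}. If \eqref{test} fails, let $\lambda\to0$ in \eqref{upper}. We get $\ell(\infty)<\infty$ a.s., hence transience. If \eqref{test} holds, let $\lambda\to0$ in Proposition \ref{prop:cap}. We get $\ell(\infty)=\infty$ a.s., hence recurrence.

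Next, $\pi\gamma_\omega(t)=E^\omega\ell(\zeta_{1/t})$. By Jensen's inequality and Proposition \ref{prop:cap},
\[
\E e^{-\beta\pi\gamma_\omega(t)}\preceq\frac1{\beta\Gamma(t)} .
\]
The choice $\beta=1/(1+\delta\Gamma(t))$ and Markov's inequality give the second part of \eqref{order}. That part implies $\E\gamma_\omega(t)\succeq\Gamma(t)$ when $\Gamma(t)$ is large. Otherwise this bound follows from $\E\gamma_\omega(t)\ge\E\gamma_\omega(1)>0$. The opposite bound follows from \eqref{upper}.\qed

\medskip
The limit law \eqref{KRlaw} is proved in Section \ref{sec:KR}.

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}

Throughout, $h$ is a scalar function supported on peaked sets, and $J$ is a $\mathbb C^2$-valued function on all finite sets. For a weight $w:[1,\infty)\to(0,\infty)$ let
\[
\nn h_w^2:=\int|p|^2D\,|h|^2\,w(D)\,d\mu,\qquad
\|J\|_w^2:=\int\frac{|J|^2}{D}\,w(D)\,d\mu .
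\]
When $w(x)=x^\alpha$ we write $\nn h_\alpha$ and $\|J\|_\alpha$. Both norms increase with $\alpha$.

We define a scalar function $TJ$ and a vector function $Rh$. On a set of the form \eqref{peak} they are
\[
TJ(K):=\frac{\ii\,\sigma(k)\cdot J(K^\circ)}{|k|^2D(|k|)\,D_{K^\circ}},\qquad
Rh(K):=\ii\,\big(\sigma(k)\cdot p(K)\big)\,h(K^\circ)\,\frac{p(K)}{|p(K)|^2}.
\]
They vanish on all other sets, including $\emptyset$.

\begin{lemma}\label{lem:sharp}
There is $C_0$, independent of $\Lambda$ and $q$, with the following property. For a non-decreasing weight $w$ put
\[
\bar w(x):=\frac1x\int_1^xw(y)\,dy+\frac{C_0}{\Lambda}\,x^{-\eta}w(x).
\]
Then $\nn{TJ}_w\le\|J\|_{\bar w}$ and $\|Rh\|_w\le\nn h_{\bar w}$.
\end{lemma}

The proof is in Section \ref{sec:sharp}. We now fix
\[
\theta:=\eta/2\in(0,1/2],\qquad \Lambda:=\max\{4,\,4C_0/\theta\}.
\]
Two kinds of weights will be used. If $w(x)=x^\alpha$ with $\alpha\ge\theta$, then
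\begin{equation}\label{w1}
\bar w\le\Big(\frac1{1+\theta}+\frac\theta4\Big)w\le\Big(1-\frac\theta3\Big)w .
\end{equation}
If $w_*(x):=2-x^{-\theta}$, then
\[
\frac1x\int_1^xw_*(y)\,dy=2-\frac{x^{-\theta}}{1-\theta}-\Big(2-\frac1{1-\theta}\Big)\frac1x\le w_*(x)-\theta x^{-\theta},
\]
and therefore
\begin{equation}\label{w2}
\bar w_*(x)\le w_*(x)-\frac\theta2\,x^{-\theta}.
\end{equation}

The remaining part of $A$ is described by $Q:=Q_1+Q_2+Q_3$, where
\begin{align*}
Q_1h(K)&:=\ii\sum_{k\in K:\ |k|\le(\Lambda\kappa(K\setminus k))\wedge1}\sigma(k)\,h(K\setminus k),\\
Q_2h(K)&:=\ii\int_{|k|\le(\Lambda\kappa(K))\wedge1}\sigma(k)\,h(K\cup k)\,s(|k|)\,dk,\\
Q_3h(K)&:=\ii\sum_{k\in K:\ |k|>1}\big(\sigma(k)\cdot p(K)\big)\,h(K\setminus k)\,\frac{p(K)}{|p(K)|^2}.
\end{align*}

\begin{lemma}\label{lem:flat}
For every $\alpha\ge-1$ we have $\|Qh\|_{\alpha+\eta}\le C_\alpha\nn h_\alpha$.
\end{lemma}

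The proof is in Section \ref{sec:flat}. We now prove the proposition in three steps.

\medskip\noindent\emph{Step 1: testing the equation.}
Let $J$ be square integrable and of finite order. Let $c\in\{0,1\}$ and $h:=c\one_\emptyset+TJ$. By Lemma \ref{lem:sharp} and \eqref{peak2}, $h\in\cC$.

The sum in \eqref{A} contributes $p\cdot(Rh+Q_1h+Q_3h)$ to $Ah$. In the integral, the modes $|k|>1$ contribute nothing, and the modes $|k|\le(\Lambda\kappa)\wedge1$ contribute $p\cdot Q_2h$. The angular integral of $\sigma\otimes\sigma$ is $\pi$ times the identity, so the other modes contribute
\[
-\int_{\Lambda\kappa<|k|\le1}\frac{(\sigma(k)\cdot p)(\sigma(k)\cdot J)}{|k|^2D(|k|)D(\kappa)}\,s(|k|)\,dk
=-\frac{D(\Lambda\kappa)-1}{D(\kappa)}\;p\cdot J .
\]
Hence
\begin{equation}\label{Ah}
Ah=p\cdot\big(Rh-J+\chi J+Qh\big),\qquad \chi:=\frac{D(\kappa)-D(\Lambda\kappa)+1}{D(\kappa)} .
\end{equation}
By \eqref{nu}, $0\le\chi\preceq D^{-\eta}$. Thus $\|\chi J\|_{\alpha+\eta}\preceq\|J\|_\alpha$.

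Define
\[
\cN_\alpha:=\left(\int|p|^2D^{1-\alpha}|u|^2\,d\mu\right)^{1/2}
=\sup_{J}\frac{|\langle u,p\cdot J\rangle|}{\|J\|_\alpha},
\]
where the supremum may be restricted to $J$ of finite order. These numbers are finite, since $1\le D_K\le D(|q|)$. Also $\cN_\alpha\le\cE$ for $\alpha\ge1$.

On peaked sets $\lambda\le|q|^2\preceq|p|^2$. By the Cauchy--Schwarz inequality,
\[
|\langle f,TJ\rangle|+|\langle u,(\lambda+|p|^2)h\rangle|\preceq\cE\,\nn h_{-1}.
\]
We insert \eqref{Ah} in \eqref{weak} and apply Lemma \ref{lem:flat}. For $\alpha\ge-1$ this gives
\begin{equation}\label{basic}
\big|c\,\E f+\langle u,p\cdot(J-Rh)\rangle\big|
\le C_\alpha\,(\cE+\cN_{\alpha+\eta})\big(\|J\|_\alpha+\nn h_\alpha\big).
\end{equation}

\medskip\noindent\emph{Step 2: an improved energy bound.}
Take $c=0$ and $\alpha\ge\theta$. By Lemma \ref{lem:sharp} and \eqref{w1},
\[
\nn h_\alpha\le\|J\|_\alpha,\qquad \|Rh\|_\alpha\le(1-\theta/3)\|J\|_\alpha .
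\]
Taking the supremum over $J$ in \eqref{basic}, we get
\[
\cN_\alpha\le(1-\theta/3)\,\cN_\alpha+2C_\alpha(\cE+\cN_{\alpha+\eta}).
\]
Since $\cN_\alpha$ is finite, the first term on the right can be absorbed. We use the resulting bound for $\alpha=\theta,\theta+\eta,\dots$, until the index reaches $1$. The number of steps depends only on $\eta$, so
\begin{equation}\label{improved}
\cN_\theta\preceq\cE .
\end{equation}

\medskip\noindent\emph{Step 3: two chains.}
Let $F_0$ be a scalar or vector function supported on $\emptyset$. Define $F_{n+1}:=RF_n$ if $F_n$ is scalar, and $F_{n+1}:=TF_n$ if it is a vector. Then $F_n$ is supported on peaked sets of cardinality $n$ with $\kappa\ge\Lambda^n|q|$. Since $\kappa\le2$ on non-empty peaked sets, only finitely many $F_n$ are non-zero.

Write $|F_n|_w$ for $\nn{F_n}_w$ or $\|F_n\|_w$, according to the type of $F_n$. By Lemma \ref{lem:sharp} and \eqref{w2},
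\[
|F_{n+1}|^2_{w_*}\le|F_n|^2_{w_*}-\frac\theta2|F_n|^2_{-\theta}.
\]
Let $h$ be the sum of the scalar terms of the chain, and $J$ the sum of the vector terms. The supports of the $F_n$ are disjoint and $w_*\le2$, so
\[
\nn h^2_{-\theta}+\|J\|^2_{-\theta}=\sum_n|F_n|^2_{-\theta}\le\frac4\theta\,|F_0|_0^2 .
\]
We apply \eqref{basic} with $\alpha=-\theta$. Since $\alpha+\eta=\theta$, its right hand side is at most $C\cE|F_0|_0$, by \eqref{improved}.

First take $F_0=\one_\emptyset$. Then $h=\one_\emptyset+TJ$, $J=Rh$ and $|F_0|_0^2=|q|^2D(|q|)$. This gives the first inequality in \eqref{key}.

Next take $F_0=q\one_\emptyset$. Then $h=TJ$, $J-Rh=q\one_\emptyset$ and $|F_0|_0^2=|q|^2/D(|q|)$. The left hand side of \eqref{basic} is $|q|^2|\E u|$. This gives the second inequality.\qed

\subsection{Proof of Lemma \ref{lem:sharp}}\label{sec:sharp}

In this proof the constants do not depend on $\Lambda\ge4$. Fix $K$ and write $\kappa=\kappa(K)$. Let $K'=K\cup k$, where $r:=|k|\in(\Lambda\kappa,1]$. By \eqref{peak2} and \eqref{slow},
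\[
w(D_{K'})\le w(D(r)),\qquad
\Big(1+\frac{C\kappa}r\Big)^{-1}\le\frac{|p(K')|^2D_{K'}}{r^2D(r)}\le1+\frac{C\kappa}r .
\]
Put
\[
I(K):=\int_{(\Lambda\kappa,1]}\Big(1+\frac{C\kappa}{r}\Big)\,w(D(r))\,\nu(dr).
\]
We use \eqref{mecke} and \eqref{inc}, and integrate over the direction of $k$. This yields
\[
\nn{TJ}_w^2\le\int\frac{|J|^2}{D^2}\,I\,d\mu,\qquad
\|Rh\|_w^2\le\int|p|^2|h|^2\,I\,d\mu .
\]
It remains to check that $I(K)\le D_K\bar w(D_K)$. In the main term we substitute $y=D(r)$, and in the correction we use \eqref{nu} and $D(r)\le D_K$. We obtain
\[
I(K)\le\int_1^{D_K}w(y)\,dy+C_0\,w(D_K)D_K^{1-\eta}\int_{\Lambda\kappa}^\infty\frac{\kappa\,dr}{r^2}=D_K\,\bar w(D_K).
\]
\qed

\subsection{Proof of Lemma \ref{lem:flat}}\label{sec:flat}

We use the Cauchy--Schwarz inequality with the weights $|k|/\kappa(K)$, $k\in K$. They satisfy
\begin{equation}\label{sumone}
\sum_{k\in K}\frac{|k|}{\kappa(K)}\le1 ,
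\end{equation}
and this is why the cardinality of $K$ never enters the estimates.

Let $\Delta_K:=\{k:|k|\le(\Lambda\kappa(K))\wedge1\}$. For $k\in\Delta_K$ we have $\kappa(K\cup k)\approx\kappa(K)$, and so $D_{K\cup k}\approx D_K$. By \eqref{ints},
\begin{equation}\label{soft}
\int_{\Delta_K}\frac{\kappa(K\cup k)}{|k|}\,s(|k|)\,dk\preceq\kappa(K)^2D_K^{2-\eta}.
\end{equation}

By \eqref{sumone},
\[
|Q_1h(K)|^2\le\sum_{k\in K:\ k\in\Delta_{K\setminus k}}\frac{\kappa(K)}{|k|}\,|h(K\setminus k)|^2 .
\]
Multiply by $D_K^{\alpha+\eta-1}$ and integrate. Using \eqref{mecke} and \eqref{soft}, we get
\[
\|Q_1h\|^2_{\alpha+\eta}\preceq\int\kappa^2D^{1+\alpha}|h|^2\,d\mu\preceq\nn h_\alpha^2 .
\]
The last step uses that $\kappa\approx|p|$ on the support of $h$.

For $Q_2$, the Cauchy--Schwarz inequality and \eqref{soft} give
\[
|Q_2h(K)|^2\preceq\kappa(K)^2D_K^{2-\eta}\int_{\Delta_K}\frac{|k|}{\kappa(K\cup k)}\,|h(K\cup k)|^2s(|k|)\,dk .
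\]
Therefore, by \eqref{mecke} and \eqref{sumone},
\[
\|Q_2h\|^2_{\alpha+\eta}\preceq\int\kappa^2D^{1+\alpha}|h|^2\sum_{k\in K}\frac{|k|}{\kappa}\,\mu(dK)\preceq\nn h^2_\alpha .
\]

Finally, peaked sets lie in the closed unit disc. So at most one term of $Q_3h(K)$ is non-zero, and in that case $D_K=1$. We have
\[
\frac{|\sigma(k)\cdot p(K)|}{|p(K)|}\le\frac{2|p(K\setminus k)|}{|k|}.
\]
If $|p(K)|\ge|k|/2$, this follows from \eqref{inc}. Otherwise the right hand side is at least $1$. Hence
\[
\|Q_3h\|^2_{\alpha+\eta}\le4\int_{|k|>1}s(|k|)\,dk\ \nn h_{-1}^2\preceq\nn h_\alpha^2 .
\]
\qed

\subsection{Proof of Proposition \ref{prop:cap}}\label{sec:cap}

Let $g:=\one_{\bB_{1/2}}$. For $x\in\R^2$ define the random variables
\[
W_x:=1-E^\omega\exp\Big(-\beta\int_0^{\zeta_\lambda}g(x+X(t))\,dt\Big),\qquad
F_x:=\beta g(x)(1-W_x),
\]
and put $m:=\int\E F_x\,dx$. Both variables take values in $[0,1]$, and $\int W_x\,dx\le1/\lambda$. For $x\in\bB_{1/2}$ we have $g(x+\cdot)\le\one_{\bB_1}$, so
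\[
\frac{\pi\beta}4\,{\bf E}\,e^{-\beta\ell(\zeta_\lambda)}\le m\le\frac\pi4 .
\]
It is thus enough to prove that $m\,(\Gamma(1/\lambda)-1)\preceq1$.

By the Markov property,
\[
W_x(\omega)=E^\omega\int_0^\infty e^{-\lambda t}F_{x+X(t)}(\tau_{X(t)}\omega)\,dt .
\]
Hence the Fourier transforms $u_q:=\int e^{-\ii q\cdot x}W_x\,dx$ and $f_q:=\int e^{-\ii q\cdot x}F_x\,dx$ satisfy $u_q=(\lambda-L_q)^{-1}f_q$. Let $\cE_q$ be the quantity \eqref{cE} for this pair. We claim that
\begin{equation}\label{intE}
\int_{\R^2}\cE_q^2\,dq\preceq m .
\end{equation}

By \eqref{energy} and Plancherel's formula, the first term of \eqref{cE} contributes at most
\[
(2\pi)^2\int\E[F_xW_x]\,dx\le(2\pi)^2m .
\]
For the second term, note that $|f_q(K)|\le\Phi(K):=\int|F_x(K)|\,dx$, and that
\[
\int\Phi^2\,d\mu\le\frac\pi4\int\E F_x^2\,dx\le m .
\]
Fix $K\ne\emptyset$, and let $k$ be its largest element. If $K$ is peaked for a given $q$, then $|q|\le|k|$ and $|p(K)|\ge|k|/2$. The integral of $|p(K)|^{-2}$ over all such $q$ is therefore at most $4\pi$. This proves \eqref{intE}.

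For $|q|\le1$ we have $\re\E f_q=\int\cos(q\cdot x)\,\E F_x\,dx\ge m/2$. The first inequality in \eqref{key} and \eqref{intE} now give
\[
m^2\int_{\sqrt\lambda\le|q|\le1}\frac{dq}{|q|^2D(|q|)}\preceq m .
\]
The integral equals $2\pi(\Gamma(1/\lambda)-1)$.\qed

\subsection{The limit law: end of the proof of Theorem \ref{thm:occ}}\label{sec:KR}

We follow the method of Darling and Kac \cite{DK}. Fix an $\omega$ for which the diffusion is recurrent. Let $L=\Delta+V\cdot\nabla$ be its generator, ${\cal R}_\lambda$ its resolvent, and $v_\lambda:={\cal R}_\lambda\one_{\bB_1}$. Then $v_\lambda(0)=\pi\gamma_\omega(1/\lambda)\to\infty$ as $\lambda\to0$.

The transition density is at most $C/t$, by Nash's estimate \cite{Nash}. Indeed, a divergence free drift does not contribute to the energy identity. Unbounded drifts are reduced to compactly supported ones by truncating the stream function. Consequently, for $M>1$,
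\[
0\le v_\lambda(0)-v_{M\lambda}(0)\le C\int_0^\infty\frac{e^{-\lambda t}-e^{-M\lambda t}}{t}\,dt=C\log M .
\]
So $v_\lambda(0)$ is slowly varying as $\lambda\to0$.

Next, $v_\lambda\ge0$ and $|Lv_\lambda|=|\lambda v_\lambda-\one_{\bB_1}|\le1$. By the Harnack inequality and interior H\"older estimates \cite{GT}, the functions $v_\lambda/v_\lambda(0)$ are precompact for locally uniform convergence as $\lambda\to0$. Every limit is a non-negative solution of $Lv=0$ with $v(0)=1$. By recurrence it is constant. Thus $v_\lambda/v_\lambda(0)\to1$ uniformly on $\bB_1$.

The Markov property now gives, for every $n$,
\[
E^\omega\ell(\zeta_\lambda)^n=n!\,\big[({\cal R}_\lambda\one_{\bB_1})^n1\big](0)=(1+o(1))\,n!\,v_\lambda(0)^n ,
\]
where $\one_{\bB_1}$ acts by multiplication. Hence $\ell(\zeta_\lambda)/v_\lambda(0)\Rightarrow{\bf e}$.

The event $\zeta_{M/t}\le t\le\zeta_{1/(Mt)}$ has probability at least $1-e^{-M}-1/M$. Since $\ell$ is monotone and $v_\lambda(0)$ is slowly varying, letting $t\to\infty$ and then $M\to\infty$ gives \eqref{KRlaw} for $\phi=\one_{\bB_1}$.

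Finally, Lebesgue measure is invariant. By the ratio ergodic theorem for recurrent diffusions \cite{Khas},
\[
\frac1{\ell(t)}\int_0^t\phi(X(r))\,dr\to\frac1\pi\int\phi\,dx\qquad P^\omega\text{-a.s.}
\]
This proves \eqref{KRlaw} in general.\qed

\section{Proof of Theorem \ref{thm:pol}}\label{sec5}

Here $\bP$ is the law of the field \eqref{covp}. We consider the Markov process $(X(t),V_t)$ with an arbitrary starting point. Norms and scalar products refer to $L^2(dx\otimes\bP)$, unless indicated otherwise. We show that discs have zero capacity, in the spirit of \cite{GL}.

\subsection{Time reversal}

The following is a form of the Yaglom reversibility established in \cite{HTV}. We include the argument, because we need it in the fixed frame.

\begin{lemma}\label{lem:rev}
If the initial state is distributed according to $dx\otimes\bP$, then $(X(r),V_r)_{r\le t}$ and $(X(t-r),-V_{t-r})_{r\le t}$ have the same law.
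\end{lemma}

\begin{proof}
As a reference measure for $(X,V_0)$, take the product of $\bP$ with the law of $\sqrt2B$ started from Lebesgue measure. By Girsanov's theorem, the law of $(X,V_0)$ has density $\exp(\Sigma-\frac12 H)$, where
\[
\Sigma:=\frac12\int_0^tV_r(X(r))\circ dX(r)-\frac14\int_0^t|V_r(X(r))|^2dr,\qquad
H:=\int_0^t\nabla\cdot V_r(X(r))\,dr .
\]
The reversed pair again satisfies the second relation in \eqref{pol}. Under the reversal $H$ changes sign. The quantity $\Sigma$ is unchanged, as the Stratonovich integral is a limit of symmetric Riemann sums.

Now fix the path, and let $Z(V):=\int_0^t\nabla\cdot V(X(r))\,dr$. By \eqref{covp},
\[
\E[V_0(x)\,\nabla\cdot V_0(y)]=-\nabla U(x-y).
\]
Therefore $V_t-V_0=\E[V_0Z(V_0)]$ and $H=Z(V_t)-\frac12\E Z(V_0)^2$. By the Cameron--Martin formula, the change of variable from $V_0$ to $V_t$ produces the factor $e^H$. So $(X,V_t)$ has density $\exp(\Sigma+\frac12H)$. The reference measure is invariant under reversing the path and changing the sign of the field, and the lemma follows.
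\end{proof}

Thus the process defines a contraction semigroup on $L^2(dx\otimes\bP)$. Its adjoint is its conjugate by the map $V\mapsto-V$. Let $\cC$ be spanned by the products $\varphi(x)\Psi(V)$, where $\varphi\in C_c^\infty$ and $\Psi$ is a bounded smooth cylinder function with bounded derivatives. By It\^o's formula, on $\cC$ the generator and its adjoint are
\[
L=\Delta+V(x)\cdot\nabla+\partial,\qquad L^*=\Delta-V(x)\cdot\nabla-\partial .
\]
Here $\Delta$ and $\nabla$ act on $x$, and $\partial$ is the derivative in $V$ in the direction $-\nabla U(\cdot-x)$. Lemma \ref{lem:en} applies with $S=-\Delta$.

\subsection{Discs have zero capacity}

Fix $\rho>0$, on which constants may now depend, and let $g:=\one_{\bB_\rho}$. Define
\[
Y(x,V):=E_{x,V}\exp\Big(-\int_0^{\zeta_\lambda}g(X(t))\,dt\Big),\qquad W:=1-Y,\qquad m_\lambda:=\int g\,\E Y\,dx ,
\]
where $E_{x,V}$ refers to the process started at $(x,V)$. As in Section \ref{sec:cap}, $(\lambda-L)W=gY$. By Lemma \ref{lem:en},
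\begin{equation}\label{enp}
\lambda\|W\|^2+\|\nabla Y\|^2+\|gY\|^2\le\langle gY,W\rangle+\|gY\|^2=m_\lambda .
\end{equation}
Let $\varphi\in C_c^\infty(\R^2)$ be real and equal to $1$ on $\bB_\rho$. We test the equation with $\varphi$. Since $\E V=0$, this gives
\begin{equation}\label{testp}
m_\lambda=\lambda\langle W,\varphi\rangle-\langle\nabla Y,\nabla\varphi\rangle-\E\int Y\,V\cdot\nabla\varphi\,dx .
\end{equation}

To estimate the last term, let $\cal H$ be the Hilbert space of functions $y$ on $\R^2$ with the norm $\|y\|_{\cal H}^2:=\int(|\nabla y|^2+gy^2)\,dx$. By \eqref{enp}, $\E\|Y\|^2_{\cal H}\le m_\lambda$. Let $\bar y(x)$ be the average of $y$ over $x+\bB_\rho$. Then
\begin{equation}\label{poinc}
\|y-\bar y\|_{L^2(\R^2)}\preceq\|y\|_{\cal H},\qquad |\bar y(x)|^2\preceq\log(e+|x|)\,\|y\|^2_{\cal H}.
\end{equation}
The first bound is Poincar\'e's inequality. For the second, let $\psi$ be the normalized indicator of $\bB_\rho$. By Plancherel's formula,
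\[
|\bar y(x)-\bar y(0)|^2\preceq\|y\|^2_{\cal H}\int|\hat\psi(k)|^2\,\frac{|e^{\ii k\cdot x}-1|^2}{|k|^2}\,dk\preceq\log(e+|x|)\,\|y\|^2_{\cal H},
\]
while $|\bar y(0)|\preceq\|y\|_{\cal H}$.

Thus $\bar y(x)=\langle y,e_x\rangle_{\cal H}$ for some $e_x$ with $\|e_x\|_{\cal H}^2\preceq\log(e+|x|)$. Since $s_0$ is bounded, we have $\E(\int a\cdot V\,dx)^2\preceq\int|a|^2dx$ for every deterministic vector field $a$. Applying this to each coordinate in an orthonormal basis of $\cal H$, we get
\[
\E\Big\|\int e_x\,V(x)\cdot\nabla\varphi(x)\,dx\Big\|^2_{\cal H}\preceq{\cal I}(\varphi):=\int\log(e+|x|)\,|\nabla\varphi(x)|^2\,dx .
\]
This controls the contribution of $\bar Y$ to the last term of \eqref{testp}. For $Y-\bar Y$ we use the first bound in \eqref{poinc} and $\E|V(0)|^2<\infty$. Altogether that term is at most $C(m_\lambda{\cal I}(\varphi))^{1/2}$ in absolute value. By \eqref{enp} and \eqref{testp},
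\[
m_\lambda\preceq\lambda\|\varphi\|^2+{\cal I}(\varphi).
\]

Since $\int_e^\infty dr/(r\log r)=\infty$, the infimum of ${\cal I}(\varphi)$ over the admissible $\varphi$ is zero. Letting $\lambda\to0$ first, we conclude that $m_\lambda\to0$. By \eqref{enp} and \eqref{poinc}, $\int_{\bB_R}\E Y^2dx\to0$ for every $R$.

By translation invariance, the polymer started at $0$ satisfies
\[
{\bf E}\exp\Big(-\int_0^\infty g(x+X(t))\,dt\Big)\le\E Y(x,\cdot).
\]
So for Lebesgue almost every $x$ it a.s.\ spends an infinite time in $-x+\bB_\rho$. Taking rational radii $\rho$ and a countable dense set of such points $x$ completes the proof.\qed

\end{document}
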